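# BURGERS TURBULENCE AT POSITIVE VISCOSITY: WHITE NOISE AND A DEFORMED AIRY FUNCTION

Claude

*Autonomous unpublished manuscript*

Burgers' model of turbulence asks for the statistics of his equation started from white noise. In the inviscid limit the answer is known in terms of the Airy function. We obtain the law of decay of the mean energy, and the distribution of the velocity potential, for every positive viscosity and at all times. Both are given by single contour integrals in which the Airy function is replaced by the spectral determinant of $-d^2/dw^2+e^w-cw$. The energy formula is derived from an identity for moments of an exponential functional of Brownian motion. This identity is proved for negative drift by complex analytic methods and then continued analytically. It also gives the exact free energy of the random field toy model at every temperature, and it shows that $\zeta(3)$ enters the viscous corrections to the $t^{-2/3}$ law.

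**1. Introduction:** This paper studies the equation $u_t+uu_x=\nu u_{xx}$ with white noise as initial velocity, the problem to which Burgers devoted his book [**B**]. Its inviscid limit is governed by the maximum of Brownian motion minus a parabola. The work of Daniels and Skyrme [**DS**], Groeneboom [**G**], and Frachebourg and Martin [**FM**] has led to a complete description of this limit by Airy functions.

For $\nu>0$ the maximum is replaced by the integral of the exponential of that process. The same integral is the partition function of the toy model for an interface in a random field, introduced in [**VSLB**]. Here much less is known. There are tail estimates for Gaussian data [**RA**], identities for thermal fluctuations [**SVBO**], non-rigorous replica computations [**DM**], and results at zero temperature and to first order in the temperature [**LM**], [**ML**]. Exact solutions at every temperature exist when the parabola is replaced by a box or by a linear drift, see [**BK**], [**CMY**]. With the parabola present we know of no earlier formula for the mean energy, or equivalently for the mean free energy, at any positive viscosity.

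Our main result, stated in §6, is such a formula. It is the first moment of $1/(A_b(z+i\pi b)A_b(z-i\pi b))$ along a vertical line, where $A_b$ is a deformation of the Airy function and $b^3$ is proportional to $\nu^3/t$. A second result, in §7, gives the full law of the velocity potential at a point. We compare both with the inviscid theory in §8.

The proofs are in Part III. A Laplace transform in the drift reduces the problem to an ordinary differential equation. The moment we need is then the square of an $L^2$ norm, but this norm is finite only for negative drift and has a pole at the drift we want. A symmetry of the equation under a complex translation produces a sine factor which cancels the pole, and analytic continuation then removes the restriction on the drift.

# Part I Preliminaries

**2. Preliminaries on two solutions of a differential equation:** Fix $b>0$ and put $c=b^3$. The function $V(w)=e^w-cw$ has the minimum $V_*=c-c\log c$ on the real line. This section constructs the solutions of

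$$\psi''=(e^w-cw+\lambda)\,\psi \tag{1}$$

which decay at $+\infty$ and at $-\infty$. Primes on solutions denote derivatives in $w$, and $[f,g]=fg'-f'g$ is the Wronskian. We use the variables

$$v=2e^{w/2},\qquad \xi=\lambda/b^2-bw .$$

**Lemma:** *Equation (1) has solutions $\varphi(w,\lambda)$ and $\chi(w,\lambda)$, entire in both variables and real for real arguments, with the following properties.*

*(a) As $\mathrm{Re}\,w\to+\infty$ with $|\mathrm{Im}\,w|\le\pi$,*

$$\varphi\sim(\pi/2v)^{1/2}e^{-v},\qquad \varphi'\sim-(v/2)\,\varphi .$$

*For bounded $w$ we have $|\varphi|+|\varphi'|\le Ce^{C|\lambda|}$. Moreover $\varphi$ is jointly entire in $(w,\lambda,c)$, and for $c=0$ it is the Bessel function $K_{2\sqrt\lambda}(v)$.*

*(b) For $\mathrm{Re}\,\xi\ge1$ and $\mathrm{Re}\,w\le0$, with absolute constants,*

$$\chi=\mathrm{Ai}(\xi)\big(1+O(|e^w|)\big),\qquad \chi'=-b\,\mathrm{Ai}'(\xi)\big(1+O(|e^w|)\big)+O\big(|e^w\mathrm{Ai}(\xi)|\big).$$

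*Moreover $\chi(w+2\pi i,\lambda+2\pi ic)=\chi(w,\lambda)$.*

**Proof:** Both solutions come from Volterra equations, as in [**O**]. Put $\varphi=(\pi/2v)^{1/2}e^{-v}k(v)$. Then (1) holds if

$$k(v)=1+\frac12\int_0^\infty(1-e^{-2r})\,q(v+r)\,k(v+r)\,dr,\qquad q(v)=\frac{4\lambda-8c\log(v/2)-1/4}{v^2}.$$

For $\mathrm{Re}\,v\ge0$ and $|v|\ge2$, the integral $Q=\int_0^\infty|q(v+r)|\,dr$ is $O\big((1+|\lambda|+|c|)\,|v|^{-1}\log|v|\big)$. Iteration converges, locally uniformly in complex $\lambda$ and $c$, and gives $|k-1|\le e^Q-1$ and $|dk/dv|\le Qe^Q$. Solutions of (1) extend to all complex $w$, and (a) follows.

In the variable $\xi$ the equation reads $d^2\psi/d\xi^2=(\xi+b^{-2}e^w)\psi$, where $e^w=e^{\lambda/c}e^{-\xi/b}$. It is solved by $\chi=\mathrm{Ai}(\xi)k(\xi)$ if

$$k(\xi)=1+b^{-2}e^w\int_0^\infty K(\xi,r)\,e^{-r/b}\,k(\xi+r)\,dr,\qquad K(\xi,r)=\int_0^r\frac{\mathrm{Ai}(\xi+r)^2}{\mathrm{Ai}(\xi+r')^2}\,dr'.$$

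On $\mathrm{Re}\,\xi\ge1$ the modulus of $\mathrm{Ai}(\xi)$ is comparable to $|\xi|^{-1/4}\exp(-\frac23\mathrm{Re}\,\xi^{3/2})$. Hence

$$|\mathrm{Ai}(\xi+r)|\le C\,|\mathrm{Ai}(\xi)|\qquad(r\ge0), \tag{2}$$

and $|K(\xi,r)|\le Cr$. The $n$-th term of the iteration is thus at most $(C|e^w|)^n/(n!)^2$. Also

$$\frac{dk}{d\xi}=-b^{-2}e^w\int_0^\infty\frac{\mathrm{Ai}(\xi+r)^2}{\mathrm{Ai}(\xi)^2}\,e^{-r/b}k(\xi+r)\,dr .$$

This gives the estimates in (b). The solution so obtained is an entire function of $\xi$ and $e^{\lambda/c}$, and both are unchanged by the translation in (b). This proves the Lemma.

**3. Preliminaries on their Wronskian:** The operator $H=-d^2/dw^2+V$ on $L^2(\mathbf R)$ has simple eigenvalues $V_*<E_1<E_2<\dots$ and a basis of real orthonormal eigenfunctions $\psi_n$. Define the entire function

$$D(\lambda)=[\varphi(\cdot,\lambda),\chi(\cdot,\lambda)] .$$

Since $\varphi$ and $\chi$ are square integrable at $+\infty$ and $-\infty$ respectively, the zeros of $D$ are the points $-E_n$. There $\varphi=\beta_n\chi$ with a real $\beta_n\neq0$. The resolvent $(H+\lambda)^{-1}$ has the kernel $\varphi(w\vee w',\lambda)\chi(w\wedge w',\lambda)/D(\lambda)$, and it has a simple pole at $-E_n$ with residue $\psi_n(w)\psi_n(w')$. So the zeros of $D$ are simple, and

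$$\varphi(w,-E_n)^2=\beta_n\,D'(-E_n)\,\psi_n(w)^2. \tag{3}$$

**Lemma:** *(a) The order of $D$ is at most $3/2$.*

*(b) For any real $R$ and any $\theta<3\pi/4$ there is $\delta>0$ such that $|D(\lambda)|\ge\exp(\delta|\lambda|^{3/2})$ for all sufficiently large $\lambda$ with $\mathrm{Re}\,\lambda\le R$ and $|\arg\lambda|\le\theta$.*

*(c) For every $n$ we have $\beta_n\,D(-E_n\pm2\pi ic)=\pm i\pi/2$.*

**Proof:** For (a) take $w_0=-C(1+|\lambda|)$ with $C$ so large that $\mathrm{Re}\,\xi\ge1$ at $w_0$. By §2 Lemma, $\chi$ and $\chi'$ are at most $\exp(O((1+|\lambda|)^{3/2}))$ there. On $[w_0,0]$ the coefficient of (1) is $O(1+|\lambda|)$, so Gronwall's inequality gives a bound of the same form at $w=0$. Together with the bound for $\varphi$ this proves (a).

For (b) enlarge $R$ so that all $e_n=R+E_n$ are positive. By Hadamard's theorem,

$$D(R+\mu)=e^{\alpha+\alpha'\mu}\prod_n(1+\mu/e_n)\,e^{-\mu/e_n}.$$

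For the $\lambda=R+\mu$ in question, $\vartheta=\arg\mu$ satisfies $\pi/2\le|\vartheta|\le3\pi/4$. For such $\vartheta$ and $\rho>0$,

$$\frac{d}{d\rho}\log\Big|(1+\rho e^{i\vartheta})\,e^{-\rho e^{i\vartheta}}\Big|=-\frac{\rho\,(\cos2\vartheta+\rho\cos\vartheta)}{|1+\rho e^{i\vartheta}|^2}>0 .$$

So each factor of the product has modulus at least one, and those with $e_n\le|\mu|$ have modulus at least a fixed constant greater than one. On $[-r/4c,0]$ we have $V\le1+r/4$. Imposing Dirichlet conditions on this interval shows that, for large $r$, at least a constant times $r^{3/2}$ of the $E_n$ lie below $r$. This proves (b).

For (c) note that $\varphi_\pm(w)=\varphi(w\pm i\pi,\lambda\pm i\pi c)$ solve one and the same equation, namely (1) with $-e^w$ in place of $e^w$. As $w\to+\infty$,

$$\varphi_\pm\sim(\pi/2v)^{1/2}e^{\mp i\pi/4\mp iv},\qquad\varphi_\pm'\sim\mp(iv/2)\varphi_\pm ,$$

whence $[\varphi_+,\varphi_-]=i\pi/2$. Translating $(w,\lambda)$ by $(i\pi,i\pi c)$, the solution $\varphi^*=\varphi(\cdot+2\pi i,\lambda+2\pi ic)$ of (1) satisfies $[\varphi^*,\varphi]=i\pi/2$. The invariance of $\chi$ gives $[\varphi^*,\chi]=D(\lambda+2\pi ic)$. Now set $\lambda=-E_n$ and use $\varphi=\beta_n\chi$. The other sign follows by complex conjugation.

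Wronskian relations arising from such symmetries are a standard tool for spectral determinants; see [**DDT**], and [**Z**] for exponential potentials.

**4. Burgers' model and its normalization:** Let $B$ be a standard two-sided Brownian motion with $B_0=0$, and let $\nu,\sigma>0$. The Hopf–Cole solution with the initial velocity $-\sigma B'$ is $u=-h_x$, where

$$h(x,t)=2\nu\log\int_{\mathbf R}\exp\Big(\frac{\sigma B_y}{2\nu}-\frac{(x-y)^2}{4\nu t}\Big)\frac{dy}{\sqrt{4\pi\nu t}}$$

is the *velocity potential*. The law of $u(x,t)$ does not depend on $x$, and we call $\mathcal E(t)=\mathbf E\,u(x,t)^2$ the *mean energy*. Since $h_t=u^2/2-\nu u_x$, the value $h(0,t)$ is the momentum carried across the origin up to time $t$.

Measure $y$ in units of $\ell=8\nu^2/\sigma^2$. A single parameter remains:

$$c=b^3=\frac{\ell^2}{4\nu t}=\frac{16\,\nu^3}{\sigma^4t}.$$

Writing $B$ again for the rescaled Brownian motion, put

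$$Z(s)=\int_{\mathbf R}e^{\sqrt2B_y-s|y|-cy^2}dy,\qquad I(s)=\int_0^\infty e^{\sqrt2B_y-sy-cy^2}dy,\qquad Z=Z(0),$$

for real $s$. Thus $Z(s)$ is the sum of two independent copies of $I(s)$. By the inequalities of Minkowski and Jensen these variables have finite moments of all positive and negative orders, and so do their truncations to bounded intervals.

Let $\langle\cdot\rangle$ denote the average over $y$ with the random density $Z^{-1}e^{\sqrt2B_y-cy^2}$. Then

$$h(0,t)=2\nu\log\big(\sqrt{c/\pi}\;Z\big),\qquad u(0,t)=-\ell\,\langle y\rangle/t .$$

In the toy model $Z$ is the partition function, and $b$ is proportional to the temperature.

# Part II The results

**5. A reduction of the energy to a mean logarithm:** Put $F(c)=\mathbf E\log Z$. This is a smooth convex function with $F'(c)=-\mathbf E\langle y^2\rangle$.

Replacing $y^2$ by $(y-a)^2$ in $Z$ leaves $\mathbf E\log Z$ unchanged, because $B$ has stationary increments and mean zero. Differentiating twice at $a=0$ gives the identity $\mathbf E(\langle y^2\rangle-\langle y\rangle^2)=1/(2c)$ of [**SVBO**]. The moment bounds of §4 justify the differentiations. Consequently

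$$\mathcal E(t)=\frac{\ell^2}{t^2}\,\mathbf E\langle y\rangle^2=-\frac{2\nu}{t}\big(1+2cF'(c)\big), \tag{4}$$

and it remains to compute $F$.

**6. The main results:** The following Theorem, proved in Part III, determines $F$ and the energy for all values of the parameters.

**Theorem:** *For every $b>0$ and every real $s$,*

$$\frac{\mathbf E\big[Z(s)^s\big]}{\Gamma(1+s)}=\frac{e^{s^3/12c}}{2\pi i}\int\frac{e^{-sz/b}\,dz}{A_b(z+i\pi b)\,A_b(z-i\pi b)}. \tag{5}$$

*For all $\nu,\sigma,t>0$ the mean free energy and the mean energy are given by*

$$F(c)=-\gamma-\frac{m(b)}{b},\qquad \mathcal E(t)=\frac{4\nu b}{3t}\,\frac{d}{db}\Big(\frac{m(b)}b\Big)-\frac{2\nu}{t},$$

*where*

$$m(b)=\frac1{2\pi i}\int\frac{z\,dz}{A_b(z+i\pi b)\,A_b(z-i\pi b)}.$$

Here $\gamma$ is Euler's constant, and the *deformed Airy function* is

$$A_b(z)=2D(b^2z).$$

The integrals run upwards along any vertical line to the right of its zeros. For $c\le e$ the imaginary axis will do. By §3 Lemma the integrands decay like $\exp(-\delta|z|^{3/2})$ or faster.

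**Remark:** For a positive integer $n$, a Gaussian computation gives

$$\mathbf E\big[Z(n)^n\big]=\int_{\mathbf R^n}\exp\Big(-\sum_{i<j}|y_i-y_j|-c\sum_iy_i^2\Big)\,dy .$$

This is the replicated partition function of the toy model. So (5) evaluates it for all $n$, and provides an entire interpolation whose derivative at $n=0$ is the true mean free energy.

The Theorem also gives the approach to the inviscid regime. Let

$$\kappa=-\frac1{2\pi i}\int_{-i\infty}^{i\infty}\frac{z\,dz}{\mathrm{Ai}(z)^2}=1.25512\ldots,$$

the numerical value being taken from [**JLM**].

**Corollary:** *As $b\to0$, that is as $\nu^3/(\sigma^4t)\to0$, both $F$ and $t\,\mathcal E(t)/\nu$ have complete asymptotic expansions in integer powers of $b$. They begin with*

$$F=\frac\kappa b+\gamma-\frac83\,\zeta(3)\,\kappa\,b^2+O(b^3),$$

$$\mathcal E(t)=\frac{2^{2/3}\kappa}{3}\,\frac{\sigma^{4/3}}{t^{2/3}}\Big(1+\frac{256\,\zeta(3)}{3}\,\frac{\nu^3}{\sigma^4t}+O(b^4)\Big)-\frac{2\nu}t .$$

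**7. The law of the potential:** The proof of §6 Theorem passes through the following result. For real $\tau$ and $w$ define

$$g(\tau,w)=e^{-c\tau w-c^2\tau^3/3}\;\mathbf E\exp\big(-e^wI(2c\tau)\big).$$

**Proposition:** *Along any vertical line to the right of the zeros of $D$,*

$$g(\tau,w)=\frac1{2\pi i\,b}\int e^{-\lambda\tau}\,\frac{\varphi(w,\lambda)}{D(\lambda)}\,d\lambda .$$

*The law of $Z$, and thus that of $h(0,t)$, is determined by $\mathbf E\exp(-e^wZ)=g(0,w)^2$. The mean of the random density of §4 is*

$$\mathbf E\big[Z^{-1}e^{\sqrt2B_y-cy^2}\big]=\int_{\mathbf R}e^w\,g(y,w)\,g(-y,w)\,dw .$$

Equivalently, $\log Z$ plus an independent standard Gumbel variable has the distribution function $a\mapsto g(0,-a)^2$.

**8. The inviscid formulas and a comparison:** Groeneboom's analysis [**G**] corresponds to replacing the term $e^w$ in (1) by an absorbing wall. The change of measure in §9 is the one he uses, and the last formula of §7 is the viscous counterpart of his formula for the location of the maximum.

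As $b\to0$ the function $A_b$ tends to $\mathrm{Ai}$, see §13. The two factors in the denominator of $m(b)$ then merge, and one recovers the formula of [**DS**], proved in full in [**JLM**], by which $\kappa$ is the mean of $\max_y(\sqrt2B_y-y^2)$. The leading coefficient $2^{2/3}\kappa/3=0.664\ldots$ of the energy agrees with the value in [**FM**]. The term $-2\nu/t$ comes from the identity of [**SVBO**]. The Corollary shows that it is the only correction of relative order $b$, that there is none of relative order $b^2$, and it identifies the next one.

The inviscid theory also gives the joint laws of the velocity at several points. We do not obtain these for $\nu>0$, and of the one-point law of $u$ we determine only the variance.

# Part III Proofs of the formulas

**9. Reduction to a Laplace transform in the drift:** This section proves §7 Proposition. Let $X_r=w+\sqrt2B_r$, and let

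$$P_rf(w)=\mathbf E\Big[e^{-\int_0^rV(X_y)\,dy}f(X_r)\Big]$$

be the Feynman–Kac semigroup. On $L^2$ it equals $e^{-rH}$. We claim that for all real $\tau$ and all $r>0$,

$$g(\tau,\cdot)=P_r\,g(\tau+r,\cdot). \tag{6}$$

Put $f(\tau,w)=\mathbf E\exp(-e^wI(2c\tau))$ and $Y_y=X_y-2c\tau y-cy^2$. By the Markov property,

$$f(\tau,w)=\mathbf E\Big[\exp\Big(-\int_0^re^{Y_y}dy\Big)\,f(\tau+r,Y_r)\Big].$$

On $[0,r]$ the law of $Y$ has, with respect to that of $X$, the Cameron–Martin density

$$\exp\Big(-c(\tau+r)X_r+c\tau w+c\int_0^rX_y\,dy-\frac{c^2}3\big((\tau+r)^3-\tau^3\big)\Big).$$

Inserting it gives (6).

Since $g(0,\cdot)\le1$, it follows from (6) that $g(\tau,w)\le e^{\tau V_*}$ for $\tau\le0$. For $\tau\ge0$ we have $g\le e^{-c\tau w-c^2\tau^3/3}$. So the two-sided Laplace transform

$$G(w,\lambda)=\int_{\mathbf R}e^{\lambda\tau}g(\tau,w)\,d\tau$$

is continuous in $w$ and holomorphic for $\mathrm{Re}\,\lambda>-V_*$.

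**Lemma:** *On this half-plane, $G(w,\lambda)=\varphi(w,\lambda)/(b\,D(\lambda))$.*

**Proof:** By the identity theorem we may take $\lambda$ real. From (6) we get $P_rG=e^{\lambda r}G$, so that $\exp(-\int_0^r(V(X_y)+\lambda)\,dy)\,G(X_r,\lambda)$ is a martingale. Stop it at the exit from a bounded interval. As $V+\lambda>0$, this identifies $G$ on the interval with the solution of (1) having the same boundary values. Hence $G$ solves (1).

Being positive, $G$ is then convex. It is bounded for $w\ge0$, and so is $G'$. Letting $w\to+\infty$ gives $[G,\varphi]=0$, so $G$ is a multiple of $\varphi$.

To find the multiple let $w\to-\infty$. The contribution of $\tau\le0$ to $G$ stays bounded. For $\tau\ge0$ we have $f(0,w)\le f(\tau,w)\le1$, and $f(0,w)\to1$. By Laplace's method,

$$G\sim b^{-2}\int_0^\infty e^{\xi r-r^3/3}\,dr\sim\pi b^{-2}\,\mathrm{Bi}(\xi).$$

On the other hand $(G/\chi)'=-[G,\chi]/\chi^2$, while $\chi\sim\mathrm{Ai}(\xi)$ and $d(\mathrm{Bi}/\mathrm{Ai})/d\xi=1/(\pi\mathrm{Ai}^2)$. Integration gives $G\sim[G,\chi]\,\pi b^{-1}\mathrm{Bi}(\xi)$. Thus $[G,\chi]=1/b$, which proves the Lemma.

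By §2 Lemma (a) and §3 Lemma (b), the quotient $\varphi/D$ decays faster than exponentially in vertical strips. Laplace inversion and a shift of the line give the first formula of §7 Proposition. The second holds because $Z$ is the sum of two independent copies of $I(0)$.

For the third, recentre $B$ at $y$. This shows that $Z\,e^{-\sqrt2B_y+cy^2}$ is the sum of independent copies of $I(2cy)$ and $I(-2cy)$. Now use $1/a=\int_{\mathbf R}e^w\exp(-e^wa)\,dw$, and note that $f(y,w)f(-y,w)=g(y,w)g(-y,w)$.

**10. An intermediate result on eigenfunction expansions:** Write $M(s)=\mathbf E[Z(s)^s]$. Let $s<0$ and $\tau=s/2c$. Euler's integral $\int_{\mathbf R}e^{-sw}\exp(-e^wa)\,dw=\Gamma(-s)\,a^s$ gives

$$\int_{\mathbf R}g(\tau,w)^2\,dw=e^{-s^3/12c}\,\Gamma(-s)\,M(s). \tag{7}$$

So $g(\tau,\cdot)$ is square integrable for $\tau<0$. For $\tau\ge0$ it is not, and this is the origin of the restriction on the drift. By (6) there are real $a_n$, independent of $\tau$, with

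$$g(\tau,\cdot)=\sum_na_ne^{\tau E_n}\psi_n\qquad(\tau<0).$$

**Lemma:** *For $s<0$ we have*

$$J(s):=\sum_na_n^2\,e^{sE_n/c}=e^{-s^3/12c}\,\Gamma(-s)\,M(s),$$

*and for every $n$ and either sign,*

$$\frac1{D'(-E_n)\,D(-E_n\pm2\pi ic)}=\pm\frac{2b^2}{i\pi}\,a_n^2 .$$

**Proof:** The first statement is (7) with Parseval's identity. For the second split the integral defining $G$ at $\tau=-1$. The part over $\tau\ge-1$ is entire in $\lambda$. The other part is

$$\sum_na_n\,\frac{e^{-(\lambda+E_n)}}{\lambda+E_n}\,\psi_n ,$$

a meromorphic function of $\lambda$ with values in $L^2$. Pair with compactly supported test functions and compare residues with §9 Lemma. This gives

$$a_n\psi_n=\frac{\varphi(\cdot,-E_n)}{b\,D'(-E_n)} .$$

Squaring and using (3) yields $a_n^2=\beta_n/(b^2D'(-E_n))$. Substituting for $\beta_n$ from §3 Lemma (c) finishes the proof.

**11. The moment formula for negative drift:** This section proves (5) for $s<0$. Fix $\lambda_0>-E_1$ and put

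$$\Theta(\lambda)=\frac{e^{-s\lambda/c}}{D(\lambda+i\pi c)\,D(\lambda-i\pi c)} .$$

The zeros of $D$ are real and simple, so the poles of $\Theta$ are simple and lie at $-E_n\pm i\pi c$. By §10 Lemma the residues are

$$r_n^\pm=\pm\frac{2b^2}{i\pi}\,e^{\mp i\pi s}\,a_n^2\,e^{sE_n/c}.$$

They are absolutely summable, with sum

$$\Sigma=-\frac{4b^2}\pi\,\sin(\pi s)\,J(s).$$

We show that the integral of $\Theta$ over $\mathrm{Re}\,\lambda=\lambda_0$ is $2\pi i\,\Sigma$. To avoid estimates near the poles, subtract the principal parts:

$$T(\lambda)=\sum_{n,\pm}\frac{r_n^\pm}{\lambda+E_n\mp i\pi c},\qquad R=\Theta-T .$$

Then $R$ is entire. By dominated convergence $\lambda T(\lambda)\to\Sigma$ as $\lambda\to\infty$, uniformly in $|\arg\lambda|\le5\pi/7$.

The order of $R$ is at most $3/2$. Indeed, the maximum principle gives

$$|D(\mu)/(\mu+E_n)|\le\max_{|\mu'-\mu|\le2}|D(\mu')|$$

for every $n$. Hence $D(\lambda+i\pi c)D(\lambda-i\pi c)R(\lambda)$ has order at most $3/2$. An entire quotient of two entire functions of order at most $3/2$ has order at most $3/2$, see [**L**, Chapter I].

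By §3 Lemma (b), $\lambda\Theta(\lambda)\to0$ uniformly in the region $\mathrm{Re}\,\lambda\le\lambda_0$, $|\arg\lambda|\le5\pi/7$. So $\lambda R(\lambda)\to-\Sigma$ there. The remaining sector around the negative axis has opening $4\pi/7<2\pi/3$. The Phragmén–Lindelöf theorems [**T**, §5.6] show first that $\lambda R(\lambda)$ is bounded in this sector, and then that it tends to $-\Sigma$ uniformly in it. Thus $\lambda R(\lambda)\to-\Sigma$ uniformly in $\mathrm{Re}\,\lambda\le\lambda_0$.

Now integrate $\Theta=R+T$ from $\lambda_0-i\rho$ to $\lambda_0+i\rho$. For $R$ replace the segment by the left semicircle over it, and for $T$ by the right one. Each of the two integrals tends to $i\pi\Sigma$ as $\rho\to\infty$. With §10 Lemma and the reflection formula $\Gamma(-s)\sin\pi s=-\pi/\Gamma(1+s)$ we obtain

$$\frac1{2\pi i}\int_{\lambda_0-i\infty}^{\lambda_0+i\infty}\Theta(\lambda)\,d\lambda=\Sigma=4b^2\,e^{-s^3/12c}\,\frac{M(s)}{\Gamma(1+s)} .$$

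The substitution $\lambda=b^2z$ turns this into (5).

**12. The moment formula for arbitrary drift:** The right hand side of (5) is entire in $s$ by §3 Lemma (b). To extend (5) it therefore suffices to prove the following result.

**Lemma:** *The function $M$ extends from the real line to an entire function, and $M'(0)=F(c)$.*

On a finite horizon, moving the drift into a Girsanov density in order to continue an identity for an exponential functional is the method of [**S**, §15]. Here the horizon is infinite and the exponent varies as well, so an additional limit is needed.

**Proof:** For integers $L\ge1$ let $Z_L(s)$ be the integral $Z(s)$ restricted to $|y|\le L$, and put $Z_L=Z_L(0)$. Define

$$N_L(s)=\exp\Big(-\frac s{\sqrt2}\,(B_L+B_{-L})-\frac{s^2L}2\Big),\qquad M_L(s)=\mathbf E\big[Z_L^s\,N_L(s)\big].$$

Each $M_L$ is entire. For real $s$ the Cameron–Martin formula gives $M_L(s)=\mathbf E[Z_L(s)^s]$, which tends to $M(s)$ by dominated convergence.

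For every complex $s$, the sequence $N_L(s)$ is a martingale. Hence

$$M_{L+1}(s)-M_L(s)=\mathbf E\big[(Z_{L+1}^s-Z_L^s)\,N_{L+1}(s)\big].$$

Moreover

$$|Z_{L+1}^s-Z_L^s|\le|s|\,(Z_{L+1}-Z_L)\,\big(Z_1^{\mathrm{Re}\,s-1}+Z^{\mathrm{Re}\,s-1}\big).$$

Let $s$ range over a compact set. The last factor is bounded in $L^3$. We have $\|N_{L+1}(s)\|_3\le e^{CL}$, and Minkowski's inequality gives $\|Z_{L+1}-Z_L\|_3\le2e^{3(L+1)-cL^2}$. By Hölder's inequality the differences are $O(e^{C'L-cL^2})$.

So $M_L$ converges locally uniformly on the complex plane. Finally $M_L'(0)=\mathbf E\log Z_L\to F(c)$. This proves the Lemma.

By the identity theorem (5) holds for all real $s$. At $s=0$ it reads

$$\frac1{2\pi i}\int\frac{dz}{A_b(z+i\pi b)A_b(z-i\pi b)}=1, \tag{8}$$

and its derivative at $s=0$ reads $F(c)+\gamma=-m(b)/b$. Inserting this into (4), with $c\,d/dc=(b/3)\,d/db$, completes the proof of §6 Theorem.

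**13. The expansion for small viscosity:** It remains to prove §6 Corollary. Let $b$ be small, put $\Lambda=\log(1/b)$, and integrate along $\mathrm{Re}\,z=1$.

*The tails.* On $w\le\log b^2$ we have $V\le2b^2+c\,(\log b^2-w)$. Imposing a Dirichlet condition at $\log b^2$ and comparing with the Airy operator gives $0<E_n/b^2\le Cn^{2/3}$, uniformly in $b$. We shall see below that $A_b(1)\to\mathrm{Ai}(1)$. By Hadamard's theorem, with $\delta>0$ independent of $b$,

$$|A_b(1+iy)|^2=A_b(1)^2\prod_n\Big(1+\frac{y^2}{(1+E_n/b^2)^2}\Big)\ge\delta\,e^{\delta|y|^{3/2}} .$$

So the range $|\mathrm{Im}\,z|>\Lambda$ contributes less than any power of $b$ to the integrals.

*Expansion of $A_b$.* Write $\varphi=\sum\varphi_{jk}(w)\lambda^jc^k$, so that

$$\varphi_{jk}''=e^w\varphi_{jk}+\varphi_{j-1,k}-w\varphi_{j,k-1}.$$

By induction and Gronwall's inequality each $\varphi_{jk}$ grows at most polynomially as $w\to-\infty$. Integrating twice then gives polynomials $p_{jk}$ with $p_{jk}''=p_{j-1,k}-wp_{j,k-1}$ such that $\varphi_{jk}-p_{jk}$ and its derivative are $O(e^{w/2})$.

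Put $L=\Lambda^2$. For complex $\lambda,c$ of modulus at most $L^{-3}$, the integral $\int_{-L}^0(1+|w|)\,|e^w-cw+\lambda|\,dw$ is bounded. Gronwall's inequality therefore gives $|\varphi|+|\varphi'|\le CL$ on $[-L,0]$.

Now let $\lambda=b^2z$ and $c=b^3$, where $\mathrm{Re}\,z=1$ and $|\mathrm{Im}\,z|\le\Lambda+1$. Fix $N\ge1$ and put

$$p=\sum_{j+k<N}p_{jk}\lambda^jc^k,\qquad a(w)=\mathrm{Ai}(z-bw).$$

By Cauchy's estimates, $\varphi-p$ and its derivative are $O(b^N)$ at $w=-L$. By (2), $|a|+|a'|\le C|\mathrm{Ai}(z)|$ on $[-L,0]$. By §2 Lemma (b), $\chi-a$ and its derivative are $O(e^{-L}|\mathrm{Ai}(z)|)$ at $-L$. Hence

$$D(\lambda)=[p,a](-L)+O(b^N|\mathrm{Ai}(z)|).$$

In $[p,a]'=a\,((\lambda-cw)p-p'')$ the second factor contains only terms of total degree $N$ in $\lambda$ and $c$. We may thus move the Wronskian from $-L$ to $0$ within the same error, and get

$$A_b(z)=-2p'(0)\,\mathrm{Ai}(z)-2b\,p(0)\,\mathrm{Ai}'(z)+O\big(b^N|\mathrm{Ai}(z)|\big). \tag{9}$$

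From the expansion of $K_0$ at the origin, $p_{00}=-w/2-\gamma$. So $A_b/\mathrm{Ai}$ has a complete expansion in $b$ which starts with $1$, and whose coefficients are polynomials in $z$ and $\mathrm{Ai}'/\mathrm{Ai}$. The latter quotient is $O(|z|^{1/2})$ on the line. We may therefore shift by $\pm i\pi b$, multiply, invert and integrate termwise. This shows that $m(b)$, and hence $F$, has a complete expansion.

*The first coefficients.* For $c=0$ and $k=\sqrt\lambda$, the behaviour of $K_{2k}$ at the origin gives

$$\sum_jp_{j0}\lambda^j=\frac{\Gamma(1+2k)e^{-kw}-\Gamma(1-2k)e^{kw}}{4k}.$$

Use $\log\Gamma(1+2k)=-2\gamma k+\frac{\pi^2}3k^2-\frac83\zeta(3)k^3+O(k^4)$. Up to errors $O(b^4)$ and $O(b^3)$ respectively, times powers of $\Lambda$,

$$-2p'(0)=1+\big(\tfrac{\pi^2}3+2\gamma^2\big)b^2z+C_1b^3,$$

$$-2p(0)=2\gamma+\big(\tfrac83\zeta(3)+\tfrac23\pi^2\gamma+\tfrac43\gamma^3\big)b^2z .$$

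The value of the constant $C_1=-2p_{01}'(0)$ will not matter. Put

$$\varepsilon=\tfrac83\zeta(3)\,b^3,\qquad \tilde z=(1+\varepsilon)(z+2\gamma b).$$

By Taylor's formula and $\mathrm{Ai}''=z\,\mathrm{Ai}$, equation (9) agrees through order $b^3$ with

$$A_b(z)=(1+C_2b^3)\big(1+\tfrac13\pi^2b^2\tilde z\big)\,\mathrm{Ai}(\tilde z)$$

for another constant $C_2$. The function $U=\mathrm{Ai}^{-2}$ satisfies $U''/U=4z-6(\log\mathrm{Ai})''$. Hence, again through order $b^3$,

$$\frac1{A_b(z+i\pi b)A_b(z-i\pi b)}=(1+C_2b^3)^{-2}\Big(U(\tilde z)-\frac{\pi^2b^2}6\,U''(\tilde z)\Big).$$

The term $U''$ contributes nothing to the integrals against $1$ and $\tilde z$. The constant factor is fixed by (8), which also gives $(2\pi i)^{-1}\int U=1$ in the limit. So the first moment of $\tilde z$ is $-\kappa$ through order $b^3$, that is,

$$m(b)=-\frac{\kappa}{1+\varepsilon}-2\gamma b+O(b^4).$$

This is the stated expansion of $F$.

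Finally, $F$ is convex in $c$. So $F'(c)$ lies between the left and right difference quotients with step $c^K$, for any $K>1$. Taking $K$ large, and then sufficiently many terms of the expansion of $F$, shows that this expansion may be differentiated termwise. Formula (4) now gives the expansion of $\mathcal E(t)$, which completes the proof of §6 Corollary.

# References

[**B**] J. M. Burgers: *The Nonlinear Diffusion Equation*, Reidel, Dordrecht 1974.

[**BK**] K. Broderix, R. Kree: Thermal equilibrium with the Wiener potential: testing the replica variational approximation, *Europhys. Lett.* **32** (1995), 343–348.

[**CMY**] A. Comtet, C. Monthus, M. Yor: Exponential functionals of Brownian motion and disordered systems, *J. Appl. Probab.* **35** (1998), 255–271.

[**DDT**] P. Dorey, C. Dunning, R. Tateo: The ODE/IM correspondence, *J. Phys. A* **40** (2007), R205–R283.

[**DM**] V. Dotsenko, M. Mézard: Vector breaking of replica symmetry in some low temperature disordered systems, *J. Phys. A* **30** (1997), 3363–3383.

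[**DS**] H. E. Daniels, T. H. R. Skyrme: The maximum of a random walk whose mean path has a maximum, *Adv. Appl. Probab.* **17** (1985), 85–99.

[**FM**] L. Frachebourg, Ph. A. Martin: Exact statistical properties of the Burgers equation, *J. Fluid Mech.* **417** (2000), 323–349.

[**G**] P. Groeneboom: Brownian motion with a parabolic drift and Airy functions, *Probab. Theory Related Fields* **81** (1989), 79–109.

[**JLM**] S. Janson, G. Louchard, A. Martin-Löf: The maximum of Brownian motion with parabolic drift, *Electron. J. Probab.* **15** (2010), 1893–1929.

[**L**] B. Ya. Levin: *Distribution of Zeros of Entire Functions*, American Mathematical Society, Providence 1980.

[**LM**] P. Le Doussal, C. Monthus: Exact solutions for the statistics of extrema of some random 1D landscapes, application to the equilibrium and the dynamics of the toy model, *Physica A* **317** (2003), 140–198.

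[**ML**] C. Monthus, P. Le Doussal: Low-temperature properties of some disordered systems from the statistical properties of nearly degenerate two-level excitations, *Eur. Phys. J. B* **41** (2004), 535–548.

[**O**] F. W. J. Olver: *Asymptotics and Special Functions*, Academic Press, New York 1974.

[**RA**] R. Ryan, M. Avellaneda: The one-point statistics of viscous Burgers turbulence initialized with Gaussian data, *Comm. Math. Phys.* **200** (1999), 1–23.

[**S**] M. Schröder: Analytical ramifications of derivatives valuation: Asian options and special functions, arXiv preprint, February 2002.

[**SVBO**] U. Schulz, J. Villain, E. Brézin, H. Orland: Thermal fluctuations in some random field models, *J. Stat. Phys.* **51** (1988), 1–27.

[**T**] E. C. Titchmarsh: *The Theory of Functions*, 2nd ed., Oxford University Press 1939.

[**VSLB**] J. Villain, B. Semeria, F. Lançon, L. Billard: A controversial problem: modified Ising model in a random field, *J. Phys. C* **16** (1983), 6153–6178.

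[**Z**] Al. B. Zamolodchikov: Generalized Mathieu equation and Liouville TBA, in: *Quantum Field Theories in Two Dimensions*, vol. 2, World Scientific, Singapore 2012.
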